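\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\reals}{{\mathbb{R}}}
\newcommand{\complex}{{\mathbb{C}}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\scriptC}{{\mathcal{C}}}
\newcommand{\scriptL}{{\mathcal{L}}}
\newcommand{\scriptR}{{\mathcal{R}}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem{defn}{Definition}

\begin{document}

\title[Endpoints for multilinear Radon-like transforms]{The exact range of $L^p$ improving for analytic multilinear Radon-like transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $k$-linear generalized Radon transforms defined by real analytic submersions with one-dimensional fibres, we determine all $k$-tuples $(p_1,\ldots,p_k)$, endpoints included, for which a strong type bound holds. At each endpoint where it fails, we find the exact power of the logarithm that is lost. We also show that for $C^\infty$ submersions the answer is not determined by the Taylor series at the base point.
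\end{abstract}

\maketitle

\section{Introduction}

Fix $n,k\geq2$ and submersions $\pi_1,\ldots,\pi_k$ from a neighborhood of $0\in\reals^n$ into $\reals^{n-1}$, with $\pi_j(0)=0$. Let $a\geq0$ be a continuous function with $a(0)>0$, supported in a small ball $V$ centered at $0$. This article concerns the form
\[
S(f_1,\ldots,f_k):=\int_{\reals^n}\prod_{j=1}^k f_j\circ\pi_j(x)\,a(x)\,dx
\]
and the set of exponents $p=(p_1,\ldots,p_k)$ for which
\begin{equation}\label{strong}
|S(f_1,\ldots,f_k)|\leq C\prod_{j=1}^k\|f_j\|_{L^{p_j}(\reals^{n-1})}.
\end{equation}

For smooth $\pi_j$, this set is known apart from its boundary. Tao and Wright \cite{TW} (for $k=2$) and Stovall \cite{S} (for all $k$) associated to the $\pi_j$ a convex polyhedron $P\subset\reals^k$, and to $p$ a point $b(p)$. They proved that \eqref{strong} holds if $b(p)$ is interior to $P$, and that it fails if $b(p)\notin P$.

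Results on the boundary have required additional structure. One such structure is transversality, as in the nonlinear Loomis--Whitney inequality of Bennett, Carbery, and Wright \cite{BCW}. Another is nilpotency. Under hypotheses of this kind, Gressman \cite{G} proved restricted weak type endpoint bounds, and Christ, Dendrinos, Stovall, and Street \cite{CDSS} proved strong type endpoint bounds for $k=2$, $n\geq3$. The latter authors also showed that their estimate can fail for $k\geq3$ and for $n=2$.

We decide \eqref{strong} at every point of the boundary, for all $n$ and $k$ and all real analytic $\pi_j$. To measure how badly it can fail, we set, for $\Lambda\geq2$,
\[
A_p(\Lambda):=\sup\{|S(f_1,\ldots,f_k)| : \|f_j\|_{L^{p_j}}\leq1,\ \|f_j\|_{L^\infty}\leq\Lambda\}.
\]
Thus \eqref{strong} holds exactly when $A_p$ is bounded. We will show that whenever $b(p)\in P$, the function $A_p$ is comparable to a power of $\log\Lambda$, and that this power can be computed by linear algebra from finitely many Lie brackets at $0$.

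{\bf Notation.} We write $A\lesssim B$ or $A=O(B)$ if $|A|\leq CB$, and $A\sim B$ if both $A\lesssim B$ and $B\lesssim A$. Constants may depend on the $\pi_j$, the vector fields chosen below, $a$, and $p$, but never on the $f_j$ or on $\Lambda$. The standard basis of $\reals^k$ is $e_1,\ldots,e_k$. For $\delta\in(0,\infty)^k$ and $b\in\reals^k$, we put $\delta^b:=\prod_j\delta_j^{b_j}$ and $|b|:=\sum_j|b_j|$. Inequalities between $k$-tuples are entrywise, and logarithms are to base $2$.

\section{A pointwise form of the inequality}

If some $p_j<1$, then \eqref{strong} is false, and if $\sum_jp_j^{-1}\leq1$, then it follows from H\"older's inequality (see \cite[Section 2]{S}). We therefore assume throughout that $1\leq p_j\leq\infty$ and $\sum_jp_j^{-1}>1$. Define $b=b(p)$ by
\[
b_j:=\frac{p_j^{-1}}{\sum_ip_i^{-1}-1},\qquad\text{so that}\qquad |b|>1,\quad \frac1{p_j}=\frac{b_j}{|b|-1}.
\]

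Let the $f_j$ be bounded non-negative Borel functions with $\|f_j\|_{L^{p_j}}\leq1$, and suppose that $s:=\int_V\prod_jf_j\circ\pi_j>0$. We set
\begin{equation}\label{defmu}
\mu:=\frac{\chi_V}{s}\prod_{j=1}^kf_j\circ\pi_j,\qquad \alpha_j:=\frac{\mu_j\circ\pi_j}{\mu},
\end{equation}
where $\mu_j$ is the density of the push-forward of $\mu\,dx$ under $\pi_j$. Probabilities and expectations always refer to $\mu\,dx$. The function $\alpha_j$ is defined and positive almost surely. It is a pointwise version of the average fibre length used in \cite{TW,S}.

\begin{lemma}\label{L:half}
If $\mu\alpha^b\leq K$ on a set $G$ of probability at least $\frac12$, then $s\lesssim K^{1/(|b|-1)}$.
\end{lemma}

\begin{proof}
We have $p_jb_j=|b|-1$ if $b_j>0$, and we may assume that $f_j\leq1$ if $b_j=0$. Hence on $G$,
\[
(s\mu)^{|b|}\leq s\mu\prod_{b_j>0}(f_j\circ\pi_j)^{p_jb_j}\leq sK\prod_{b_j>0}\Bigl(\frac{(f_j\circ\pi_j)^{p_j}}{\alpha_j}\Bigr)^{b_j}.
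\]
By the definition of $\mu_j$, we have $\int_G(f_j\circ\pi_j)^{p_j}\alpha_j^{-1}\,dx\leq\int f_j^{p_j}\leq1$. Taking $|b|$-th roots and applying H\"older's inequality gives $s/2\leq(sK)^{1/|b|}$.
\end{proof}

\section{Vector fields and statement of results}

Let $X_j$ be a nonvanishing vector field tangent to the fibres of $\pi_j$, chosen to be analytic if $\pi_j$ is. We use the terminology of \cite{TW,S}. A \emph{word} $w$ is a nonempty finite sequence of letters from $\{1,\ldots,k\}$, and the $j$-th entry of $\deg w$ counts the occurrences of $j$ in $w$. Put $X_{(j)}:=X_j$ and $X_{(w,j)}:=[X_w,X_j]$. By the Jacobi identity, $[X_w,X_{w'}]$ is a linear combination, with constant coefficients, of fields $X_{w''}$ with $\deg w''=\deg w+\deg w'$.

We call $I=(w_1,\ldots,w_n)$ a \emph{basis} if $X_{w_1}(0),\ldots,X_{w_n}(0)$ are linearly independent, and we set $\deg I:=\sum_m\deg w_m$. The \emph{Newton polytope} is
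\[
P:=\operatorname{conv}\{\deg I: I\text{ is a basis}\}+[0,\infty)^k.
\]
It has finitely many vertices, and each is the degree of a basis. By Theorems 1 and 2 of \cite{S}, $S$ is not of restricted weak type $p$ when $b(p)\notin P$. We may thus confine attention to $b\in P$.

\begin{defn}\label{D:grading}
Let $b\in P$, let $F$ be the smallest face of $P$ containing $b$, and let $I=(w_1,\ldots,w_n)$ be a basis whose degree is a vertex of $F$. A \emph{grading} for $b$ is a vector $c\in\reals^k$ such that
\begin{itemize}
\item[(i)] $c\cdot b'=1$ for all $b'\in F$, and $c_j=0$ whenever $b_j=0$;
\item[(ii)] one of the numbers $c\cdot\deg w_1,\ldots,c\cdot\deg w_n$ equals $1$, and the others equal $0$.
\end{itemize}
With $\scriptC$ denoting the set of gradings, we define
\[
\kappa(b):=\sum_{c\in\scriptC}\ \sum_{j:\,c_j<0}|c_j|\,b_j.
\]
\end{defn}

We will see in Lemma~\ref{L:gradings} that $\scriptC$ has at most $n$ elements and does not depend on $I$. A grading describes a nested family of nearly extremal boxes which differ in the length of only one side. Superposing these boxes leads to our first result.

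\begin{theorem}\label{T:lower}
Let $b=b(p)\in P$. Assume either that the $\pi_j$ are real analytic, or that they are smooth and $F$ is bounded. Then
\[
A_p(\Lambda)\gtrsim(\log\Lambda)^{\kappa(b)/(|b|-1)}.
\]
\end{theorem}

The main result is that for analytic maps there is no other obstruction.

\begin{theorem}\label{T:upper}
Let the $\pi_j$ be real analytic and let $V$ be sufficiently small. If $b=b(p)\in P$, then
\[
A_p(\Lambda)\lesssim(\log\Lambda)^{\kappa(b)/(|b|-1)},
\]
and $S$ is of restricted weak type $p$.
\end{theorem}

\begin{cor}
Let the $\pi_j$ be real analytic and let $V$ be sufficiently small. Then \eqref{strong} holds if and only if $b(p)\in P$ and no grading for $b(p)$ has a negative entry. In particular, \eqref{strong} holds on the relative interior of every facet of $P$, and it holds on all of $P$ if $k=2$ and $n\geq3$.
\end{cor}

We give three examples. In the Loomis--Whitney case, $k=n$ and $b=(1,\ldots,1)$. The gradings are $e_1,\ldots,e_n$, so $\kappa(b)=0$.

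Next let $X_1=\partial_1$ and $X_2=\partial_1+x_1^{m-1}\partial_2$ on $\reals^2$, with $m\geq2$. This corresponds to fractional integration of order $1/m$. At the vertex $(m,1)$, the gradings are $(0,1)$ and $(1,1-m)$, and we recover the familiar growth $(\log\Lambda)^{(m-1)/m}$.

Finally, consider the following linearly independent fields on $\reals^5$:
\[
X_1=\partial_1,\quad X_2=\partial_2+x_1\partial_3,\quad X_3=\partial_3+x_4\partial_5,\quad X_4=\partial_4.
\]
The vertices of $P$ are $(1,1,2,2)$ and $(2,2,1,2)$. At the first, $\kappa=0$. At the second, the basis $((1),(2),(1,2),(4),(3,4))$ yields the gradings $(0,0,1,0)$ and $(0,0,-1,1)$. Hence $A_p(\Lambda)\sim(\log\Lambda)^{1/6}$ for $p=(3,3,6,3)$.

One would like the Corollary to hold for all smooth submersions. It does not, and no other criterion based on the Taylor series at $0$ can replace it.

\begin{theorem}\label{T:flat}
Let $n=k=4$ and $p=(3,\frac95,9,9)$. There are two systems of smooth submersions with the same Taylor series at $0$ such that \eqref{strong} holds for one, while $A_p(\Lambda)\sim(\log\Lambda)^{2/9}$ for the other.
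\end{theorem}

Theorems~\ref{T:lower} and~\ref{T:flat} are all that we prove in the smooth category. In particular, we do not settle the endpoint problem of Tao and Wright for $k=2$ and general $C^\infty$ maps.

\section{Related work}

\subsection*{Endpoint bounds.} It was suggested in \cite[Section 4]{S} that for analytic maps the missing endpoints are probably due to the method of proof; see also the discussion of $k=2$ in \cite[Section 11]{ChRL}. The closest earlier result is that of \cite{CDSS}. It is bilinear and assumes that the $X_j$ generate a nilpotent Lie algebra. On the other hand, it is global, uniform, and weighted, which ours is not. Weighted multilinear estimates away from the endpoints are due to Stovall \cite{S2}.

\subsection*{Brascamp--Lieb inequalities.} Nonlinear Brascamp--Lieb inequalities were proved by Bennett, Bez, Buschenhenke, Cowling, and Flock \cite{BBBCF} and, for algebraic maps, by Duncan \cite{D}. They allow fibres of any dimension, but in our setting they concern only exponents with $|b|=n$, where brackets play no role. Recent multilinear estimates involving curvature, for other classes of maps, are due to Huang \cite{H} and Rose \cite{R}.

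\subsection*{Methods.} The use of iterated flows goes back to Christ's method of refinements \cite{CCC}. Lemma~\ref{L:half} is in the spirit of the factorization theory of Carbery, H\"anninen, and Valdimarsson \cite{CHV}, who factor a density by integrating it along successive flows in the Loomis--Whitney case. In Proposition~\ref{P:norms} we carry out such a construction with norms on exterior powers in place of scalars. Comparing two scales that lie over the same fibre is an idea of Christ \cite{ChQ}, which was developed in \cite{CDSS}. Lemmas~\ref{L:coords}, \ref{L:complete}, and~\ref{L:onevar} are variants of known facts, concerning privileged coordinates \cite{B}, accessibility (\cite{K}; see also \cite{S2}), and Bernstein inequalities for analytic families \cite{FY}. We prove them in the form that we need.

\section{Nilpotent models I}\label{S:modelI}

In this section the $X_j$ need only be smooth. Fix a vertex $v$ of $P$ and a basis $I=(w_1,\ldots,w_n)$ of degree $v$. Let
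\[
T:=\{t(b'-v):t\geq0,\ b'\in P\}.
\]
This is a convex cone which contains no line. If $X_w(0)$ has a nonzero coefficient on $X_{w_m}(0)$ when it is expanded in $X_{w_1}(0),\ldots,X_{w_n}(0)$, then replacing $w_m$ by $w$ produces another basis. Hence
\begin{equation}\label{exchange}
\deg w-\deg w_m\in T.
\end{equation}

We use the coordinates $u\mapsto e^{u_nX_{w_n}}\circ\cdots\circ e^{u_1X_{w_1}}(0)$, and we assign the degree $\deg u^\gamma:=\sum_m\gamma_m\deg w_m$ to the monomial $u^\gamma$. A polynomial is \emph{homogeneous} if its monomials all have the same degree, and its \emph{total degree} is then the sum of the entries of that degree. The \emph{excess} of a term $u^\gamma\partial_m$ in the Taylor series of $X_j$ is $e_j+\deg u^\gamma-\deg w_m$.

\begin{lemma}\label{L:coords}
Every nonzero term in the Taylor series of $X_j$ has excess in $T$.
\end{lemma}

\begin{proof}
In these coordinates, $\partial^\gamma f(0)=X_{w_1}^{\gamma_1}\cdots X_{w_n}^{\gamma_n}f(0)$. We claim that for any words $z_1,\ldots,z_q$, the functional $f\mapsto X_{z_1}\cdots X_{z_q}f(0)$ is a linear combination of functionals $f\mapsto\partial^\gamma f(0)$ with $\sum_l\deg z_l-\deg u^\gamma\in T$.

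We induct on $q$. Interchanging two adjacent factors creates products of $q-1$ factors with the same sum of degrees, and the inductive hypothesis applies to these. So we may reorder the factors at will. Move each factor in turn to the far left, where only its value at $0$ matters, and replace it by its expansion in the $X_{w_m}(0)$. By \eqref{exchange}, each replacement lowers the sum of the degrees by an element of $T$. A final reordering proves the claim.

The coefficient of $u^\gamma\partial_m$ in $X_j$ is a multiple of $X_{w_1}^{\gamma_1}\cdots X_{w_n}^{\gamma_n}X_ju_m(0)$. This can be nonzero only if $\partial_m$ is one of the functionals supplied by the claim.
\end{proof}

Let $\hX_j$ be the sum of the terms of $X_j$ with excess zero. This is a polynomial vector field which lowers degrees by $e_j$. We call $(\hX_1,\ldots,\hX_k)$ the \emph{model at $v$}.

Excesses add when we form products, wedge products, or Lie derivatives, and a sum of elements of $T$ vanishes only if each summand does. Consequently, the part of excess zero of any expression built from the $X_j$ by these operations is the same expression in the $\hX_j$. In particular, $\hX_{w_m}(0)=X_{w_m}(0)=\partial_m$. The determinant of the $\hX_{w_m}$ is homogeneous of degree zero, so
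\begin{equation}\label{det1}
\det(\hX_{w_1},\ldots,\hX_{w_n})\equiv1.
\end{equation}

We note two consequences. First, $\hX_j\neq0$ if and only if $v_j>0$. Indeed, if $v_j>0$, then $j$ occurs in some $w_m$, while if $v_j=0$, no term of $X_j$ can have excess zero. Second, only constants are annihilated by all of the $\hX_j$. Hence for every homogeneous polynomial $f\neq0$, there are letters $l_1,\ldots,l_q$ such that
\begin{equation}\label{lowering}
\hX_{l_1}\cdots\hX_{l_q}f\ \text{ is a nonzero constant,}\qquad e_{l_1}+\cdots+e_{l_q}=\deg f.
\end{equation}

Now let $b$ and $F$ be as in Definition~\ref{D:grading}, and let $v$ be a vertex of $F$. Choose $\nu\in[0,\infty)^k$ so that $F$ is the set on which $\nu\cdot b'$ attains its minimum over $P$, and put $R:=\{j:\nu_j=0\}$. Then $F$ is the convex hull of its vertices plus the cone spanned by the $e_j$, $j\in R$. Since $b$ lies in the relative interior of $F$,
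\begin{equation}\label{relint}
b=\sum_{v'}\theta_{v'}v'+\sum_{j\in R}\theta_je_j,\qquad\sum_{v'}\theta_{v'}=1,
\end{equation}
where $v'$ runs over the vertices of $F$ and all coefficients are positive. If $\xi\in T$, then $\nu\cdot\xi\geq0$, and equality implies that $v+t\xi\in F$ for small $t>0$. Therefore
\begin{equation}\label{critical}
\xi\in T,\ \nu\cdot\xi=0\quad\Longrightarrow\quad c\cdot\xi=0\ \text{ for every $c$ that is constant on $F$}.
\end{equation}

\begin{lemma}\label{L:gradings}
The set $\scriptC$ does not depend on the choice of $I$, and it has the following properties.
\begin{itemize}
\item[(a)] Distinct gradings take the value $1$ on distinct words of $I$.
\item[(b)] The entries of a grading are integers not exceeding $1$, and the sets $J_c:=\{j:c_j=1\}$, $c\in\scriptC$, are disjoint.
\item[(c)] If $c\in\scriptC$, $c\cdot\deg w_m=1$, and $j\notin J_c$, then $\hX_ju_m=0$.
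\end{itemize}
\end{lemma}

\begin{proof}
Let $I'$ be a basis whose degree $v'$ is a vertex of $F$. Expanding a determinant, we may order $I'$ so that $X_{w_m'}(0)$ has a nonzero coefficient on $X_{w_m}(0)$ for each $m$. The vectors $\deg w_m'-\deg w_m$ lie in $T$ by \eqref{exchange}, and their sum $v'-v$ is orthogonal to $\nu$. By \eqref{critical}, $c\cdot\deg w_m'=c\cdot\deg w_m$ for all $m$ and all $c$ constant on $F$. This proves the independence of $I$.

If $b_j=0$ or $j\in R$, then $c_j=0$ for every grading. Otherwise $v_j'>0$ for some vertex $v'$ of $F$, so the $j$-th field of the model at $v'$ contains a term $u^\gamma\partial_m$. That term has excess zero, whence
\[
c_j=c\cdot\deg w_m-\sum_l\gamma_l\,c\cdot\deg w_l\qquad\text{for all }c\in\scriptC.
\]
Thus $c$ is determined by the numbers $c\cdot\deg w_l$, the entry $c_j$ is an integer not exceeding $1$, and $c_j=1$ forces $c\cdot\deg w_m=1$. This gives (a) and (b).

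In (c), any monomial $u^\gamma$ of $\hX_ju_m$ satisfies $\gamma_m=c\cdot\deg u^\gamma=1-c_j\geq1$. This is incompatible with $\deg u^\gamma=\deg w_m-e_j$.
\end{proof}

We write $N:=\#\scriptC$ and $J:=\bigcup_cJ_c$. Since $c\cdot b=1$ for each grading, part (b) gives
\begin{equation}\label{kappa}
\kappa(b)=\sum_{j\in J}b_j-N.
\end{equation}

\begin{proof}[Proof of the Corollary]
The first statement follows from Theorems~\ref{T:lower} and~\ref{T:upper}. If $F$ is a facet, then any grading is a positive multiple of $\nu$, so it has no negative entry.

Let $k=2$, and suppose that $c$ is a grading with, say, $c_2<0$. Then $c_1=1$. Order $I$ so that $c\cdot\deg w_1=1$. By homogeneity and Lemma~\ref{L:gradings}(c), we have $\hX_1=g\,\partial_1$ and $\hX_2=u_1^{|c_2|}Z$, where $Z$ is a vector field in the variables $u_2,\ldots,u_n$. Since $\hX_2(0)=0$, \eqref{det1} forces $g(0)\neq0$, so the homogeneous polynomial $g$ is constant. Every $\hX_w$ is then a multiple of $\partial_1$ or of $Z$, and \eqref{det1} gives $n\leq2$.
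\end{proof}

\section{Proof of Theorem~\ref{T:lower}}

Since $A_p\gtrsim1$, we may assume that $N\geq1$ and that $\Lambda$ is large. Write $\scriptC=\{c^1,\ldots,c^N\}$, and order $I$ so that $c^m\cdot\deg w_m=1$ for $m\leq N$. Let $M$ be a positive integer and let $\eps:=2^{-C_1M}$, where $C_1$ is a large constant. For $l\in\{0,\ldots,M-1\}^N$, define $\delta=\delta(l)$ and a box $B_l$ by
\[
\delta_j:=\eps^{\nu_j}\prod_{m=1}^N2^{-l_mc_j^m},\qquad B_l:=\{u:|u_m|\leq\rho\,\delta^{\deg w_m},\ 1\leq m\leq n\},
\]
where $\rho$ is a small constant. We have $\delta_j=1$ if $j\in R$, and $\eps^{2\nu_j}\leq\delta_j\leq\eps^{\nu_j/2}$ otherwise. For $m\leq N$, the $m$-th side of $B_l$ is proportional to $2^{-l_m}$, and the remaining sides do not depend on $l$. Moreover, $|B_l|\sim\delta^v=\delta^b$.

Let $\xi$ be the excess of a nonzero term of $X_j$. We claim that $\delta^\xi\leq1$. If $\nu\cdot\xi=0$, then $\delta^\xi=1$ by \eqref{critical}. The positive values of $\nu\cdot\xi$ are bounded away from zero, since only finitely many of them lie below any given bound. Also $c\cdot\xi\geq c_j-1$ for every grading $c$. So the claim holds in the remaining case once $C_1$ is large.

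If $X_j$ is analytic, we may sum its Taylor series to obtain
\begin{equation}\label{boxflow}
\delta_j|X_ju_m|\lesssim\delta^{\deg w_m}\qquad\text{on }2B_l.
\end{equation}
If $X_j$ is smooth and $F$ is bounded, then every $\nu_j$ is positive. A Taylor remainder of fixed high order is then $O(\delta^{\deg w_m})$ on $2B_l$, and \eqref{boxflow} again holds.

By \eqref{boxflow}, $e^{tX_j}B_l\subset2B_l$ whenever $|t|$ is less than a small constant times $\delta_j$. Integrating along the fibres of $\pi_j$, we find that
\[
|\pi_j(B_l)|\lesssim D_{j,l}:=\delta^b/\delta_j.
\]
Now set
\[
f_j:=\max_l\,D_{j,l}^{-1/p_j}\chi_{\pi_j(B_l)}.
\]
Then $\|f_j\|_{L^\infty}\leq2^{CM}$ and $\|f_j\|_{L^{p_j}}\lesssim M^{N/p_j}$. If $j\in J_{c^m}$, then $D_{j,l}$ is independent of $l_m$, so only indices with $l_m=0$ contribute to the maximum. Thus $\|f_j\|_{L^{p_j}}\lesssim M^{(N-1)/p_j}$ for $j\in J$.

On $B_l$ we have $\prod_jf_j\circ\pi_j\geq\prod_jD_{j,l}^{-1/p_j}=\delta^{-b}$. The sets
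\[
\{u\in B_l:|u_m|>\tfrac12\rho\,\delta^{\deg w_m}\text{ for }m\leq N\}
\]
are disjoint and have measure $\sim\delta^b$, so $S(f_1,\ldots,f_k)\gtrsim M^N$. We normalize the $f_j$ and take $M$ to be a small multiple of $\log\Lambda$. This gives $A_p(\Lambda)\gtrsim M^\vartheta$, where, by \eqref{kappa},
\[
\vartheta=N-\frac{N|b|-\sum_{j\in J}b_j}{|b|-1}=\frac{\kappa(b)}{|b|-1}.
\]
This proves Theorem~\ref{T:lower}.

\section{Nilpotent models II}

We now describe the Taylor coefficients of the Jacobians of iterated flows, and we show how gradings can be recognized from them.

A \emph{step} is a pair $(j,\beta)$, where $j$ is a letter and $\beta\geq0$ is an integer. Its degree is $(1+\beta)e_j$. A \emph{chain} $\sigma$ is a finite sequence of steps, and $\deg\sigma$ is the sum of their degrees. To a chain of length $m$ we attach an $m$-vector field by the recursion
\[
\Theta_\emptyset:=1,\qquad\Theta_{(j,\beta)\sigma}:=\scriptL_{X_j}^\beta(X_j\wedge\Theta_\sigma)=X_j\wedge\scriptL_{X_j}^\beta\Theta_\sigma,
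\]
where $\scriptL$ denotes the Lie derivative.

Fix a vertex $v$, with coordinates and model as in Section~\ref{S:modelI}, and define $\widehat\Theta_\sigma$ in the same way from the $\hX_j$. If $\sigma$ has length $n$, we write $\Theta_\sigma=Q_\sigma\,\partial_1\wedge\cdots\wedge\partial_n$, and we define $\widehat Q_\sigma$ similarly. We say that $\sigma$ is \emph{admissible at $v$} if it has length $n$ and $\widehat Q_\sigma\neq0$. In that case $\widehat Q_\sigma$ is homogeneous of degree $v-\deg\sigma$, so $\deg\sigma\leq v$. Applying \eqref{lowering} and comparing terms of excess zero, we obtain letters $l_1,\ldots,l_q$ with
\begin{equation}\label{nonvanishing}
X_{l_1}\cdots X_{l_q}Q_\sigma(0)\neq0,\qquad e_{l_1}+\cdots+e_{l_q}=v-\deg\sigma.
\end{equation}

Suppose that $v$ is a vertex of $F$ and $c\in\scriptC$. Then
\begin{equation}\label{visits}
\text{every chain admissible at $v$ has a step whose letter lies in $J_c$.}
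\end{equation}
Indeed, otherwise Lemma~\ref{L:gradings}(c) would show that the contraction of $\widehat\Theta_\sigma$ with some $du_m$ vanishes.

\begin{lemma}\label{L:complete}
Let $\sigma_0$ be a nonempty chain of length at most $n$. Suppose that on some nonempty open set, $\widehat\Theta_{\sigma_0}$ is nonvanishing and decomposable and defines an involutive distribution. Then $\sigma\sigma_0$ is admissible for some chain $\sigma$. In particular, admissible chains exist.
\end{lemma}

\begin{proof}
We construct embedded manifolds $\Sigma$ of increasing dimension with the following property. Each tangent space $T_z\Sigma$ is represented by a nonzero multivector $\Theta(z)$, where $\Theta$ is a linear combination of fields $\widehat\Theta_{\sigma\sigma_0}$ with constant coefficients (which may depend on $z$). We start from an integral manifold of the given distribution.

Suppose that $\dim\Sigma<n$. By \eqref{det1}, some $\hX_j$ fails to be tangent to $\Sigma$ at some point. For $z\in\Sigma$ near that point and $|t|$ small, the points $e^{-t\hX_j}z$ form a manifold of one more dimension. Its tangent space at $e^{-t\hX_j}z$ is represented by
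\[
\hX_j\wedge(e^{t\hX_j})^*\Theta=\sum_\beta\frac{t^\beta}{\beta!}\,\hX_j\wedge\scriptL_{\hX_j}^\beta\Theta,
\]
and the sum is finite by homogeneity. So the property persists, and on reaching dimension $n$ we obtain an admissible chain. For the last assertion, take $\sigma_0=((i,0))$ with $v_i>0$.
\end{proof}

\begin{prop}\label{P:rigid}
Let $v_i>0$, and let $c\in\reals^k$ satisfy $c_i=c\cdot v=1$. Assume that $c\cdot\deg\sigma_0\leq1$ whenever a chain admissible at $v$ ends with two steps of the form $\sigma_0=((i,d),(j,0))$. Then $c$ satisfies condition \textup{(ii)} of Definition~\ref{D:grading}.
\end{prop}

\begin{proof}
Write $Y:=\hX_i$. Let $f_0$ be a homogeneous polynomial of least total degree with $h:=Yf_0\neq0$. Thus $Y$ annihilates all homogeneous polynomials of smaller total degree, among them $h$, $\hX_jf_0$, and $\hX_jh$.

Let $j\neq i$ and $v_j>0$. We first show that $Y\wedge\hX_j\neq0$. If not, then $\hX_j$ and $Y$ annihilate the same polynomials. Hence $\hX_jf_0\neq0$, so the $j$-th entries of $\deg f_0$ and of $\deg h$ are positive. When $h$ is lowered to a constant as in \eqref{lowering}, the field $\hX_j$ must therefore act nontrivially on a polynomial of smaller total degree than $f_0$. This is a contradiction.

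Let $d_j\geq0$ be the largest integer with $Y\wedge\scriptL_Y^{d_j}\hX_j\neq0$. By maximality, $Y$ and $\scriptL_Y^{d_j}\hX_j$ span an involutive distribution where they are independent. By Lemma~\ref{L:complete}, some admissible chain ends with $((i,d_j),(j,0))$. Our hypothesis now gives
\begin{equation}\label{cjdj}
c_j\leq-d_j\leq0.
\end{equation}

Consider the ring $\scriptR:=\reals[u][1/h]$, its subring $\scriptR_0:=\ker Y$, and the element $t:=f_0/h$. We have $Yt=1$, and each element of $\scriptR$ is annihilated by a power of $Y$. If $Y^{d+1}f=0$, then $Y^d$ annihilates $f-t^dY^df/d!$. By induction, $\scriptR$ is the polynomial ring $\scriptR_0[t]$, and $Y=d/dt$.

We claim that each $\hX_j$ raises the degree in $t$ by at most $-c_j$. This is clear if $j=i$ or $v_j=0$, so consider any other $j$. If $f\in\scriptR_0$ and $d>d_j$, then $Y^d\hX_jf=(\scriptL_Y^d\hX_j)f=0$. So $\hX_jf$ has degree at most $d_j$ in $t$. In addition, $\hX_jt=(\hX_jf_0-t\hX_jh)/h$ has degree at most $1$. The claim follows from \eqref{cjdj} and the product rule.

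Consequently, $\hX_w$ raises the degree in $t$ by at most $-c\cdot\deg w$. If $c\cdot\deg w>0$, then $\hX_w$ annihilates $\scriptR_0$, so $\hX_w=(\hX_wt)Y$. If $c\cdot\deg w>1$, then also $\hX_wt=0$, so $\hX_w=0$. By \eqref{det1}, at most one of the numbers $c\cdot\deg w_m$ is positive, and none exceeds $1$. Their sum is $c\cdot v=1$, which proves (ii).
\end{proof}

\section{Proof of Theorem~\ref{T:upper}}

From now on the $X_j$ are analytic. We will attach radii $\delta_j(x)$ to each point so that $\mu\delta^b$ is bounded, and then compare $\delta_j$ with $\alpha_j$ on most of the mass of $\mu$.

We first fix some finite lists. Choose a basis for every vertex of $P$. We consider only chains of length at most $n$ whose degree is at most some vertex. For each vertex and each chain $\sigma$ admissible there, we choose letters as in \eqref{nonvanishing}. Let $\mathcal Q$ consist of the functions $Q_\sigma$ and $X_{l_m}\cdots X_{l_q}Q_\sigma$, $1\leq m\leq q$, which arise in this way.

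For each $j$, take analytic coordinates $\phi_j(y,t)=e^{tX_j}\phi_j(y,0)$ near $0$, with $\phi_j(0,0)=0$ and $\pi_j(\phi_j(y,t))=y$. In these coordinates $dx\sim dy\,dt$. We fix a small $t_0>0$, depending on the above lists, and assume that $V\subset\phi_j(\{|y|,|t|<t_0\})$ for all $j$. We also assume that the functions in \eqref{nonvanishing} are bounded away from zero on $V$. A \emph{fibre} will mean a set $V\cap\pi_j^{-1}(y)$, parametrized by $t$.

\subsection{Analytic families in one variable}

\begin{lemma}\label{L:onevar}
Let $W$ be an $\reals^d$-valued function which is analytic near the origin of $\reals^{n-1}\times\reals$, and let $t_0$ be sufficiently small. For $|y|<t_0$ and $\omega\in\reals^d$, put $h(z):=\omega\cdot W(y,z)$. Then there is a set $Z\subset\complex$ with $0\in Z$ and $\#Z\lesssim1$ such that
\[
r^\beta|h^{(\beta)}(t')|\lesssim|h(t)|
\]
whenever $|t|<t_0$, $0\leq r\leq\dist(t,Z)$, and $|t'-t|\leq2r$. The constants depend only on $W$ and $\beta$, and $\dist(t,Z)$ is a Borel function of $(y,\omega,t)$.
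\end{lemma}

\begin{proof}
Write $\omega\cdot W(y,z)=\sum_lh_l(\omega,y)z^l$. The ring of convergent power series in $(\omega,y)$ is Noetherian, so the ideal generated by the $h_l$ is generated by $h_0,\ldots,h_{l_0}$ for some $l_0$. Let $\mathfrak a$ be the ideal that these generate in the ring of convergent series in $(\omega,y,z)$. Then $\omega\cdot W\in\mathfrak a+(z^q)$ for every $q$, so $\omega\cdot W\in\mathfrak a$ by Krull's intersection theorem. Hence there is $\rho>0$ such that
\[
\sup_{z\in\complex,\ |z|\leq\rho}|h(z)|\lesssim\max_{l\leq l_0}|h_l(\omega,y)|
\]
for $|y|<\rho$ and small $\omega$, and thus for all $\omega$ by linearity.

If $h\equiv0$, we take $Z=\{0\}$. Otherwise we normalize the maximum to be $1$. Then $|h|\lesssim1$ for $|z|\leq\rho$, and by Cauchy's estimates $|h|\gtrsim1$ at some point with $|z|\leq\rho/8$. By Jensen's formula, $h$ has $O(1)$ zeros $\zeta$ in $\{|z|\leq\rho/2\}$. Let $Z$ consist of these zeros and $0$, and write $h(z)=h_*(z)\prod_\zeta(z-\zeta)$. The maximum principle gives $|h_*|\lesssim1$, and Harnack's inequality then gives $|h_*|\sim1$ on $\{|z|\leq\rho/4\}$.

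Take $t_0\leq\rho/16$. If $|z-t|\leq3\dist(t,Z)$, then $|z|\leq\rho/4$ and $|z-\zeta|\leq4|t-\zeta|$ for each $\zeta$. So $|h(z)|\lesssim|h(t)|$, and the inequality follows from Cauchy's estimates. Finally, by Hurwitz's theorem, $\dist(t,Z)$ is lower semicontinuous on the open set where $h\not\equiv0$, so it is Borel.
\end{proof}

\subsection{Norms on multivectors}

The next proposition is our substitute for the method of refinements.

\begin{prop}\label{P:norms}
Let $\mu$ be a bounded Borel probability density on $V$. There are norms $\|\cdot\|_x$ on $\bigwedge^m\reals^n$, for $x\in V$ and $0\leq m\leq n$, and Borel functions $1\leq g_j<\infty$ and $0\leq r_j\leq1$ on $V$, with the following properties. All constants are independent of $\mu$.
\begin{itemize}
\item[(a)] On each fibre of $\pi_j$, we have $\int g_j\,dt\lesssim1$ and $r_j=\dist(t,Z)$, where $Z\subset\complex$ is a set of $O(1)$ points depending on the fibre.
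\item[(b)] For the $0$-vector $1$, we have $\mu(x)\|1\|_x\leq1$. For every $n$-vector $\Theta$, we have $|\Theta|\lesssim\|\Theta\|_x$.
\item[(c)] If $x=\phi_j(y,t)$ and $x'=\phi_j(y,t')$ lie in $V$ and $|t-t'|\leq2r_j(x)$, then for the chains under consideration,
\[
r_j(x)^\beta\,\|\Theta_{(j,\beta)\sigma}(x')\|_{x'}\lesssim g_j(x)\,\|\Theta_\sigma(x)\|_x.
\]
\item[(d)] We have $r_j|X_jQ|\lesssim|Q|$ on $V$ for all $Q\in\mathcal Q$.
\end{itemize}
\end{prop}

\begin{proof}
We define norms $\|\cdot\|_x^*$ on $m$-covectors by recursion on $m$, and we let $\|\cdot\|_x$ be the dual norms. For $m=0$, put $\|\omega\|_x^*:=(1+\mu(x))|\omega|$. For $m\geq1$, put
\begin{equation}\label{defnorm}
\|\omega\|_x^*:=|\omega|+\sum_{j=1}^k\int\bigl\|\iota_{X_j}(e^{-\tau X_j})^*\omega\bigr\|^*_{e^{\tau X_j}x}\,d\tau.
\end{equation}
Here $\iota$ denotes contraction, $(e^{-\tau X_j})^*\omega$ is the covector $\omega$ carried by the flow from $x$ to $e^{\tau X_j}x$, and the integral extends over the fibre of $\pi_j$ through $x$. These norms are finite and depend measurably on $x$.

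The first part of (b) is immediate. For the second, we must show that $\|\omega\|_x^*\lesssim|\omega|$ when $m=n$. Iterate \eqref{defnorm} $n$ times. The terms not involving $\mu$ contribute $O(|\omega|)$. The others are indexed by sequences $(j_1,\ldots,j_n)$. Put
\[
\Psi_x(\tau):=e^{\tau_nX_{j_n}}\circ\cdots\circ e^{\tau_1X_{j_1}}(x).
\]
Carrying $X_{j_m}$ along the remaining flows produces $\partial_{\tau_m}\Psi_x$. So the corresponding term is at most a constant times
\[
|\omega|\int_{[-2t_0,2t_0]^n}\mu(\Psi_x(\tau))\,|\det D\Psi_x(\tau)|\,d\tau,
\]
where $\mu$ is extended by zero.

We now use a theorem of Gabrielov (see \cite[Theorem 3.14]{BM}): if a map is analytic near a compact semianalytic set, then the fibres of its restriction to that set have a bounded number of connected components. Applied to $(x,\tau)\mapsto(x,\Psi_x(\tau))$, it shows that each point has $O(1)$ preimages under $\Psi_x$ at which $\det D\Psi_x\neq0$. By the area formula, the last integral is $O(\int\mu)=O(1)$. This proves (b).

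Next fix $j$, $y$, and $m<n$, and write $x_t:=\phi_j(y,t)$. Given an $(m+1)$-covector $\omega$ at $x_0$, let $\omega_t$ be its transport to $x_t$, and define the norm
\[
[\omega]:=|\omega|+\int_{\{t\,:\,x_t\in V\}}\|\iota_{X_j}\omega_t\|_{x_t}^*\,dt.
\]
By \eqref{defnorm}, $[\omega]\lesssim\|\omega_{t'}\|^*_{x_{t'}}$ whenever $x_{t'}\in V$.

Among bases $\omega^1,\ldots,\omega^d$ with $[\omega^l]<1$ for all $l$, choose one whose determinant exceeds half of the supremum in absolute value. We take the first such basis in an enumeration of the rational ones, so the choice is Borel in $y$. By Cramer's rule, the coefficients of any $\omega$ in this basis are at most $2[\omega]$ in absolute value. The function
\[
g(x_t):=\sum_l\|\iota_{X_j}\omega_t^l\|_{x_t}^*
\]
has integral at most $d$ over the fibre.

Let $\sigma$ have length $m$, and let $W(y,t)$ be $(X_j\wedge\Theta_\sigma)(x_t)$ carried back to $x_0$ by the flow. This function is analytic and does not depend on $\mu$. Put $h_l(t):=\langle\omega^l,W(y,t)\rangle$. Then
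\[
|h_l(t)|=|\langle\iota_{X_j}\omega_t^l,\Theta_\sigma(x_t)\rangle|\leq g(x_t)\,\|\Theta_\sigma(x_t)\|_{x_t}.
\]
On the other hand, $h_l^{(\beta)}(t')=\langle\omega_{t'}^l,\Theta_{(j,\beta)\sigma}(x_{t'})\rangle$. By our choice of basis, it follows that
\[
\|\Theta_{(j,\beta)\sigma}(x_{t'})\|_{x_{t'}}\lesssim\sum_l|h_l^{(\beta)}(t')|.
\]

Let $g_j$ be $1$ plus the sum over $m$ of the functions $g$. Apply Lemma~\ref{L:onevar} to each $h_l$, for all $m$ and $\sigma$, and to each function $t\mapsto Q(x_t)$ with $Q\in\mathcal Q$. Let $r_j$ be the distance from $t$ to the union of the resulting sets. Then (a), (c), and (d) follow.
\end{proof}

\subsection{Pointwise inequalities}

Fix $b\in P$ and $M\geq1$, and let $F$, $J$, and $N$ be as in Section~\ref{S:modelI}. We define
\[
M_j:=\begin{cases}M,&j\in J,\\ 1,&j\notin J,\end{cases}\qquad\delta_j:=\min\Bigl(r_j,\frac1{M_jg_j}\Bigr)\leq1.
\]
We discard the null set on which some $r_j$ vanishes.

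\begin{lemma}\label{L:pointwise}
Let $v$ be a vertex of $F$. Then
\begin{equation}\label{onepoint}
M^N\mu(x)\,\delta(x)^v\lesssim1.
\end{equation}
Suppose further that a chain admissible at $v$ ends with $\sigma_0=((i,d),(j,0))$. If $x=\phi_i(y,t)$ and $x'=\phi_i(y,t')$ lie in $V$ and $|t-t'|\leq2r_i(x)$, then
\begin{equation}\label{twopoint}
M^N\mu(x)\,\delta(x)^{\deg\sigma_0}\,\delta(x')^{v-\deg\sigma_0}\lesssim1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma$ be admissible at $v$. By \eqref{nonvanishing} and repeated use of Proposition~\ref{P:norms}(d), we have $|Q_\sigma|\gtrsim\delta^{v-\deg\sigma}$ on $V$. Hence by part (b),
\begin{equation}\label{lowerTheta}
\|\Theta_\sigma(x)\|_x\gtrsim\delta(x)^{v-\deg\sigma},\qquad x\in V.
\end{equation}

For an upper bound, start from $\mu(x)\|1\|_x\leq1$ and apply part (c) with $x'=x$ to the steps of $\sigma$, from last to first. A step $(j,\beta)$ costs a factor
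\[
g_jr_j^{-\beta}\leq M_j^{-1}\delta_j^{-1-\beta}.
\]
By \eqref{visits} and the disjointness of the sets $J_c$, at least $N$ of the steps have $M_j=M$. Therefore
\[
\mu(x)\|\Theta_\sigma(x)\|_x\lesssim M^{-N}\delta(x)^{-\deg\sigma}.
\]
Together with \eqref{lowerTheta}, this gives \eqref{onepoint}.

For \eqref{twopoint}, take the step $(j,0)$ at $x$, use the step $(i,d)$ to pass from $x$ to $x'$, and take all remaining steps at $x'$. This yields
\[
\mu(x)\|\Theta_\sigma(x')\|_{x'}\lesssim M^{-N}\delta(x)^{-\deg\sigma_0}\,\delta(x')^{\deg\sigma_0-\deg\sigma}.
\]
Now apply \eqref{lowerTheta} at $x'$.
\end{proof}

By \eqref{relint} and \eqref{onepoint}, we have $M^N\mu\delta^b\lesssim1$. This already gives the restricted weak type bound. Indeed, let $\Omega=V\cap\bigcap_j\pi_j^{-1}(E_j)$ have positive measure, and take $\mu=\chi_\Omega/|\Omega|$ and $M=1$. By Proposition~\ref{P:norms}(a), the set $\{\delta_j<\lambda\}$ meets each fibre of $\pi_j$ in measure $O(\lambda)$. So it meets $\Omega$ in measure $O(\lambda|E_j|)$. Hence there is a point of $\Omega$ at which $\delta_j\gtrsim|\Omega|/|E_j|$ for all $j$. It follows that $\prod_j(|\Omega|/|E_j|)^{b_j}\lesssim|\Omega|$, which is the inequality $|\Omega|\lesssim\prod_j|E_j|^{1/p_j}$.

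\subsection{Counting scales on a fibre}

Now let $\mu$ and $\alpha_j$ be given by \eqref{defmu}, where $0\leq f_j\leq\Lambda$, and take $M:=\log\Lambda$. We may assume that $s\geq1$, so $\mu\leq\Lambda^k$. Since $\mu=(\mu_j\circ\pi_j)/\alpha_j$ and $\int\mu_j=1$, any function $H\geq0$ satisfies
\begin{equation}\label{fibrewise}
\int H\mu\,dx\lesssim\sup_y\int_{\{\mu>0\}\cap\pi_j^{-1}(y)}\frac H{\alpha_j}\,dt.
\end{equation}

Let $C_0$ be a constant for which \eqref{onepoint} holds at every vertex of $F$, and define $\eta\geq0$ on $\{\mu>0\}$ by
\[
M^N\mu\,\delta^b=C_02^{-\eta}.
\]
Take logarithms and use \eqref{relint}. This expresses $\eta$ as a combination, with positive coefficients, of the non-negative quantities $\log(C_0/(M^N\mu\delta^{v'}))$ and $\log(1/\delta_j)$, $j\in R$. Thus
\begin{equation}\label{slack}
\log(M^N\mu\,\delta^{v'})=O(1+\eta),\qquad\log\delta_j=O(\eta),
\end{equation}
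for all vertices $v'$ of $F$ and all $j\in R$.

The function $1/r_i$ is not integrable along fibres, and this is the source of the logarithms in our theorems. The next lemma shows that it does no harm when $i\notin J$.

\begin{lemma}\label{L:scales}
Let $i\notin J$ and $b_i>0$. For each integer $L\geq1$, the set
\[
B_{i,L}:=\{\mu>0,\ \ \delta_i=r_i,\ \ 2^L\leq\alpha_i/r_i<2^{L+1},\ \ \eta\leq|b|(L+1)\}
\]
has probability $O(L2^{-L})$.
\end{lemma}

\begin{proof}
Fix a fibre of $\pi_i$, let $Z$ be as in Proposition~\ref{P:norms}(a), and fix $\zeta\in Z$. Let $x$ and $x'$ be points of $B_{i,L}$ on this fibre, with parameters $t$ and $t'$, such that
\[
r_i(x')=|t'-\zeta|\leq|t-\zeta|=r_i(x).
\]
Then $|t-t'|\leq2r_i(x)$. We claim that $r_i(x)\leq2^{CL}r_i(x')$.

Put $\ell_j:=\log(\delta_j(x)/\delta_j(x'))$. On $B_{i,L}$ we have $\mu\delta_i=(\mu_i\circ\pi_i)\,r_i/\alpha_i$, so the values of $\mu\delta_i$ at $x$ and $x'$ agree within a factor of $2$. With \eqref{slack}, this gives
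\begin{equation}\label{system1}
|\ell\cdot v'-\ell_i|\lesssim L\quad(v'\text{ a vertex of }F),\qquad|\ell_j|\lesssim L\quad(j\in R).
\end{equation}
If $i\in R$, the claim follows.

Otherwise, by \eqref{relint}, some vertex $v$ of $F$ has $v_i>0$. Suppose that a chain admissible at $v$ ends with $\sigma_0=((i,d),(j,0))$. Dividing \eqref{twopoint} by $M^N\mu(x)\delta(x)^v$ and using \eqref{slack}, we get $\ell\cdot(v-\deg\sigma_0)\geq-CL$. By \eqref{system1},
\begin{equation}\label{system2}
\ell\cdot\deg\sigma_0-\ell_i\leq CL.
\end{equation}

The inequalities \eqref{system1} and \eqref{system2} form a finite linear system for $\ell$. Suppose that the associated homogeneous system, obtained by replacing $L$ with $0$, has a solution $c$ with $c_i=1$. Entries $c_j$ with $b_j=0$ do not appear in the system, so we may set them equal to zero. Then $c$ satisfies condition (i) of Definition~\ref{D:grading} by \eqref{system1}. It satisfies (ii) by \eqref{system2} and Proposition~\ref{P:rigid}. So $c$ is a grading with $i\in J_c$, contrary to hypothesis.

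Therefore $c_i\leq0$ for every solution of the homogeneous system. By Farkas' lemma, the linear form $\ell\mapsto\ell_i$ is a non-negative combination of the forms that \eqref{system1} and \eqref{system2} bound from above. Hence $\ell_i\leq CL$, as claimed.

By the claim, the points of $B_{i,L}$ on our fibre with $r_i=|t-\zeta|$ occupy $O(L)$ dyadic ranges of $|t-\zeta|$. On these points $1/\alpha_i\leq2^{-L}|t-\zeta|^{-1}$, so the integral of $1/\alpha_i$ over them is $O(L2^{-L})$. We sum over $\zeta\in Z$ and apply \eqref{fibrewise}.
\end{proof}

\subsection{Conclusion of the proof}

Let $K=2^{L_0}$, where $L_0$ is a large integer. We remove three kinds of sets.

First, the expectation of $\alpha_jg_j$ is $O(1)$ by \eqref{fibrewise}. So $\{\alpha_jg_j>K\}$ has probability $O(1/K)$ for each $j$.

Second, let $j\in J$. Since $\mu\leq\Lambda^k$, the set $\{r_j<\Lambda^{-k}/K\}$ has probability $O(1/K)$. By \eqref{fibrewise}, the integral of $(\alpha_j/r_j)\mu$ over its complement is $O(M+L_0)$. So $\{\alpha_j>KMr_j\}$ has probability $O(L_0/K)$.

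Third, if $j\notin J$ and $b_j>0$, then $\bigcup_{L\geq L_0}B_{j,L}$ has probability $O(L_0/K)$ by Lemma~\ref{L:scales}.

Fix $L_0$ so that the complement $G$ of all these sets has probability at least $\frac12$. On $G$ we have
\[
\alpha_j\leq KM_j\,2^{\eta/|b|}\,\delta_j\qquad\text{whenever }b_j>0.
\]
This is immediate unless $j\notin J$, $\delta_j=r_j$, and $\alpha_j/r_j\geq K$. In that case $2^L\leq\alpha_j/r_j<2^{L+1}$ for some $L\geq L_0$, and $\eta>|b|(L+1)$ because the point does not lie in $B_{j,L}$.

Multiplying these inequalities and recalling \eqref{kappa}, we find that on $G$,
\[
\mu\alpha^b\leq K^{|b|}M^{\sum_{j\in J}b_j}\,2^\eta\mu\,\delta^b=C_0K^{|b|}M^{\kappa(b)}.
\]
By Lemma~\ref{L:half}, $s\lesssim(\log\Lambda)^{\kappa(b)/(|b|-1)}$. Since $S(f_1,\ldots,f_k)\lesssim s$, Theorem~\ref{T:upper} is proved.

\section{Proof of Theorem~\ref{T:flat}}

We use coordinates $(t,y,x,z)$ on $\reals^4$. Let $W:=t^2+\psi(y)$, where either $\psi\equiv0$ or $\psi(y)=e^{-1/|y|}$, and set
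\[
\pi_1=(y,x,z),\quad\pi_2=(t,x,z),\quad\pi_3=(t,y,z),\quad\pi_4=(t,y,z-xW).
\]
The two systems have the same Taylor series at $0$. We may take $X_1=\partial_t$, $X_2=\partial_y$, $X_3=\partial_x$, and $X_4=\partial_x+W\partial_z$. The vertices of $P$ are $(3,1,1,1)$ and $(3,1,0,2)$.

For $p=(3,\frac95,9,9)$, we have $b=(3,5,1,1)$ and $F=(3,1,1,1)+[0,\infty)e_2$. The basis $((1),(2),(3),(4,1,1))$ yields the gradings $e_3$, $e_4$, and $(1,0,0,-2)$, so $\kappa(b)=2$. When $\psi\equiv0$, Theorems~\ref{T:lower} and~\ref{T:upper} give $A_p(\Lambda)\sim(\log\Lambda)^{2/9}$.

Now let $\psi(y)=e^{-1/|y|}$, and let $\mu$ be as in \eqref{defmu}. Write $\mu'(t,y):=\int\mu\,dx\,dz$ and $\mu''(x,z):=\int\mu\,dt\,dy$, and abbreviate $\mu_j\circ\pi_j$ to $\mu_j$. Consider the functions
\begin{gather*}
H_1:=\frac{\mu_1\mu_2}{\mu''\mu},\qquad H_2:=\frac{W\mu_3\mu_4}{\mu'\mu},\qquad H_3:=\frac{\mu'\mu''}{\mu},\\
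H_4:=\frac{\alpha_1|y|}{W^{1/2}},\qquad H_5:=\frac{\alpha_2}{|y|^{1/2}}.
\end{gather*}
The first three have expectation at most $1$ by Fubini's theorem; for $H_2$ we use that $(x,z)\mapsto(z,z-xW)$ has Jacobian $W$. The last two have expectation $O(1)$, because
\[
\int_{-1}^1(t^2+e^{-1/|y|})^{-1/2}\,dt\lesssim|y|^{-1}\quad(|y|<1),\qquad\int_{-1}^1|y|^{-1/2}\,dy\lesssim1.
\]
Hence all five functions are $O(1)$ on a set of probability at least $\frac12$. But
\[
H_1H_2H_3H_4^2H_5^4=\mu\,\alpha_1^3\alpha_2^5\alpha_3\alpha_4=\mu\alpha^b.
\]
So Lemma~\ref{L:half} gives \eqref{strong}, and the theorem is proved.

\end{document}
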